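\documentclass[a4paper,reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\K}{\mathcal K}
\newcommand{\Real}{\mathcal R}
\newcommand{\Cone}{\widetilde{\mathcal R}}
\newcommand{\lin}[1]{\langle #1\rangle}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\codim}{codim}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Equality in the lower bound theorem for general polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

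\begin{abstract}
We classify Kalai's elementary polytopes, the convex polytopes with toric $g_2=0$, in every dimension. They are exactly the polytopes glued along simplices from iterated pyramids over $3$-polytopes and over second hypersimplices. We deduce that they have rational realisations and contractible realisation spaces.
\end{abstract}
\maketitle

\section{Introduction}

In \cite{kalai1} Kalai derives from a rigidity theorem of Whiteley \cite{whiteley} that every convex $d$-polytope $P$ satisfies
\[g_2(P):=f_1+f_{02}-3f_2-df_0+\binom{d+1}{2}\geq 0,\]
where $f_i$ counts the $i$-faces and $f_{02}$ the incidences between vertices and $2$-faces. For simplicial polytopes this is Barnette's lower bound theorem, and for $d\geq4$ the simplicial polytopes attaining equality are the stacked ones \cite{barnette,billeralee,kalai1}. A general polytope with $g_2=0$ is called elementary. This class is much richer: it contains all $3$-polytopes and is closed under taking faces, quotients and polars \cite{kalai2,braden}. The problem of characterising it goes back to Kalai \cite{kalai2} and is stated as open in \cite[section 1.1]{PW}. We solve it in all dimensions.

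After fixing notation in the second section, we study in the third section which loads can be resolved by a given part of an elementary polytope. The main tool is that the skew-symmetric forms induced by an infinitesimal motion on the faces around a connected set of vertices are restrictions of a single global form.

In the fourth section we prove that an elementary polytope of dimension $d\geq4$ with $(d+1)$-connected graph is a pyramid or a second hypersimplex (theorem \ref{prime}). Consequently, a polytope is elementary if and only if it can be cut along simplices into iterated pyramids over $3$-polytopes and over second hypersimplices (corollary \ref{classification}). In the fifth section we use this to extend two theorems of Steinitz on $3$-polytopes: every elementary polytope can be approximated by combinatorially equivalent rational ones, and its realisation space is contractible (theorem \ref{steinitz}). Both statements fail for general $4$-polytopes \cite{RG}.

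The closest earlier results are the description of the equality case for polytopes with only one non-simplex facet, itself simplicial, by Nevo, Pineda-Villavicencio, Ugon and Yost \cite{NPUY}, and the infinite families of elementary $2$-simple, $2$-simplicial $4$-polytopes of Paffenholz and Werner \cite{PW}. The idea of combining the rigidity of unions of vertex stars with the absence of stresses is due to Kalai \cite{kalai1}. Proposition \ref{stars} and lemma \ref{cliques} are non-simplicial versions of steps in his proof.

\section{Cuts and loads}

Here we collect what we need about graphs of polytopes and about the statics of frameworks.

Throughout, $P$ is a $d$-polytope with vertex set $V$, placed in an affine hyperplane of $U=\R^{d+1}$ which misses the origin. We write $\lin X$ for the linear span of a set $X$. The quotient by a face $F$ is denoted by $P/F$; it is a cross-section of the image of the cone over $P$ in $U/\lin F$. The following standard fact underlies Balinski's theorem \cite{balinski} and will often be used without mention. The vertices strictly on one side of a hyperplane $H$ induce a connected graph, and if there are any, then every vertex on $H$ has a neighbour among them. This applies in particular to the vertices outside a proper face.

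\begin{definition}
Let $d\geq3$. A cut of $P$ is a $(d-1)$-simplex with vertices in $V$ which equals $P\cap H$ for a hyperplane $H$ meeting the interior of $P$. It divides $P$ into two $d$-polytopes $P_1,P_2$, both with fewer vertices than $P$. We call $P$ prime if it has no cut.
\end{definition}

A cut may pass through facets. For instance, the prism over a simplex is divided into simplices by successive cuts, although it has no missing facet.

\begin{lemma}
\label{cuts}
Let $d\geq3$. If the removal of a set $T$ of at most $d$ vertices disconnects the graph of $P$, then $\conv T$ is a cut. For every cut we have $g_2(P)=g_2(P_1)+g_2(P_2)$.
\end{lemma}
\begin{proof}
Choose a hyperplane $H\supseteq T$, passing through a further vertex if $T$ does not span a hyperplane. The graph on $V\setminus T$ would be connected if $H$ supported $P$, contained a vertex outside $T$, or crossed an edge. Hence $P\cap H=\conv T$ has dimension $d-1$ and is a cut.

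The number $f_1+f_{02}-3f_2$ counts the edges together with the diagonals in a triangulation of all $2$-faces. The $\binom d2$ edges of a cut are edges or diagonals of $2$-faces of $P$, and we may use them in the triangulation. They and the $d$ vertices of the cut are counted for both $P_1$ and $P_2$, everything else for exactly one of them. The second claim follows since $\binom d2-d^2+\binom{d+1}2=0$.
\end{proof}

Let $X\subseteq P$ be a finite set whose affine hull has dimension $k$. The space of (equilibrium) loads on $X$ is the kernel
\[R(X):=\ker\Big(\bigoplus_{p\in X}p\wedge\lin X\longrightarrow {\textstyle\bigwedge^2}\lin X\Big)\]
of the summation map. This map is surjective, so $\dim R(X)=k|X|-\binom{k+1}2$. The space $R(X)$ is spanned by the loads $[p,q]$ with $p,q\in X$, which have the component $p\wedge q$ at $p$, the component $q\wedge p$ at $q$, and no others. Loads on subsets are extended by zero.

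A linear form on $\bigoplus_{p\in X}p\wedge U$ is a family $m=(m_p)$ with $m_p\in U^*$ and $m_p(p)=0$. Its value on $[p,q]$ is $m_p(q)+m_q(p)$. By the definition of $R(X)$, it vanishes on $R(X)$ if and only if there is a skew-symmetric form $B$ on $\lin X$ such that $m_p=B(p,\cdot)$ on $\lin X$ for all $p\in X$.

Triangulate the $2$-faces of $P$ by diagonals in any way. We call the edges of $P$ and the chosen diagonals bars, and identify the bar $pq$ with the load $[p,q]$. We use the following two known results.

\begin{theorem}[Whiteley \cite{whiteley}]
\label{whiteley}
The bars of a convex polytope span $R(V)$.
\end{theorem}

Thus $P$ is elementary if and only if its bars form a basis of $R(V)$. This is always the case for $d\leq3$.

\begin{theorem}[Kalai's monotonicity; \cite{BM}, {\cite[theorem 1.2]{braden}}]
\label{monotone}
For every face $F$ of $P$,
\[g_2(P)\geq g_2(F)+g_1(F)\,g_1(P/F)+g_2(P/F),\]
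where $g_1(F)=f_0(F)-\dim F-1$. In particular, if $P$ is elementary, then so are $F$ and $P/F$, and at least one of them is a simplex.
\end{theorem}

\begin{example}
\label{examples}
Taking the pyramid over a polytope of dimension at least $3$ adds $f_0$ bars, one vertex and one dimension, so it does not change $g_2$. A second hypersimplex of dimension $d$ is a polytope combinatorially equivalent to the convex hull of the edge midpoints of a $d$-simplex. It has $\binom{d+1}2$ vertices of degree $2(d-1)$ and only triangular $2$-faces, so it is elementary.
\end{example}

\section{Loads on elementary polytopes}

In this section $P$ is elementary. A diagonal at a vertex $v$ becomes an interior point of an edge of $P/v$. In order to argue by induction on vertex figures we therefore admit certain points besides the vertices.

\begin{definition}
A point of $P$ is admissible if it is a vertex or lies on an edge $e$ for which $P/e$ is a simplex. Two points are close if they lie in a common face of dimension at most $2$.
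\end{definition}

Note that two points which are not close lie in at most one common $3$-face.

\begin{notation}
Let $W$ be a finite set of admissible points and $\K$ a set of faces. We denote by $R_W(\K)$ the span of all $[p,q]$ such that $p,q\in W$ are close and lie in a common member of $\K$. We abbreviate $R_W(\{F\})$ to $R_W(F)$. The set of $3$-faces containing a vertex $v$ is denoted by $\K_v$.
\end{notation}

\begin{lemma}
\label{intersection}
Let $d\geq2$ and let $X\supseteq V$ be a finite set of admissible points.
\begin{enumerate}
\item $R_X(F)=R(X\cap F)$ for every face $F$.
\item For $W\subseteq X$ and sets of faces $\K,\K'$ we have
\[R_W(\K)\cap R_X(\K')=R_W(\{F\cap F':F\in\K,\ F'\in\K'\}).\]
\item If $R_X(\K)=R(X)$, then every edge and every non-triangular $2$-face lies in a member of $\K$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $p\in X\cap F$ the vertices of $F$ close to $p$ span $\lin F$. Hence any load on $X\cap F$ is congruent modulo $R_X(F)$ to a load on $V\cap F$, and (1) follows from theorem \ref{whiteley}.

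For an edge $e$ put $C_e=R(X\cap e)$ and $C_e^W=R(W\cap e)$. Let $G$ be a $2$-face. The two edges at a vertex of $G$ have independent directions. So the sum of the $C_e$ with $e\subset G$ is direct, and it meets $R(W\cap G)$ in the sum of the $C_e^W$. Choose a complement $C_G^W$ of the latter sum in $R(W\cap G)$, and extend it to a complement $C_G$ of the former sum in $R(X\cap G)$. Then
\[\dim C_e=|X\cap e|-1,\qquad \dim C_G=|X\cap G|-3.\]
A point of $X\setminus V$ lies on one edge and on $d-1$ two-dimensional faces. As $P$ is elementary, these dimensions therefore add up to $\dim R(X)$. By (1) we get $R(X)=\bigoplus_\tau C_\tau$, where $\tau$ runs over all edges and $2$-faces. Moreover, $R_X(\K)$ and $R_W(\K)$ are the sums of the $C_\tau$ and of the $C_\tau^W$, respectively, over those $\tau$ which lie in a member of $\K$. This gives (2) and (3).
\end{proof}

Next we determine the loads which are resolved around a connected set of vertices.

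\begin{proposition}
\label{stars}
Let $d\geq4$ and let $X$ be as above. Let $S\neq\emptyset$ be a set of vertices inducing a connected graph. Let $\K$ be a set of faces meeting $S$ which contains $\K_v$ for all $v\in S$. For $p\in X$ denote by $E_p\subseteq U$ the span of $p$ and of the members of $\K$ containing $p$. Then
\[R_X(\K)=\{\lambda\in R(X):\lambda_p\in p\wedge E_p\text{ for all }p\in X\},\]
and this space has codimension $\sum_{p\in X}\codim E_p$ in $R(X)$. If $p$ is close to a vertex of $S$, then $E_p=U$.
\end{proposition}
\begin{proof}
The last claim holds because the $3$-faces containing a given $2$-face span $U$. The inclusion ``$\subseteq$'' is clear.

Let $m$ be a linear form vanishing on $R_X(\K)$. By lemma \ref{intersection}(1) it induces a skew-symmetric form $B_F$ on $\lin F$ for each $F\in\K$. It suffices to show that all $B_F$ are restrictions of one form $B$ on $U$. Indeed, $m_p-B(p,\cdot)$ then vanishes on $E_p$, so $m$ vanishes on the right hand side.

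Let $v\in S$. We first find a form $B_v$ on $U$ with $m_p=B_v(p,\cdot)$ for $p=v$ and for all neighbours $p$ of $v$. Subtracting a global form, we may assume $m_v=0$. Then $m_p(v)=0$ for each neighbour $p$, so the $m_p$ descend to $U/\lin v$. The resulting family vanishes on the bars of $P/v$, because the $2$-faces of $P/v$ come from $\K_v$. Theorem \ref{whiteley} for $P/v$ yields $B_v$. It restricts to $B_F$ whenever $v\in F\in\K$, since $v$ and its neighbours in $F$ span $\lin F$.

Now let $v,w\in S$ be adjacent. Then $B_v-B_w$ vanishes on the span of every $3$-face containing the edge $vw$. So its kernel contains every $2$-face containing $vw$, and these faces span $U$. Hence $B_v=B_w$, and the connectedness of $S$ gives the form $B$.

Finally, the points with $E_p=U$ span $U$. So arbitrary components at the other points can be completed to a load, which gives the codimension.
\end{proof}

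\begin{lemma}
\label{cliques}
Let $d\geq4$ and $v\in V$.
\begin{enumerate}
\item If $p\neq v$ is admissible and close to $v$, then its image in $P/v$ is admissible.
\item If two admissible points are close to each other and to $v$, then they lie in a common member of $\K_v$.
\item Any $k$ pairwise close admissible points lie in a face of dimension at most $k$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $G$ be the smallest face containing $v$ and $p$. We may assume $\dim G=2$, and must show that $P/G$ is a simplex. If $G$ is not a triangle, this is theorem \ref{monotone}. Otherwise $p$ is an interior point of an edge $e\subset G$, and $P/G$ is a quotient of the simplex $P/e$.

(2) Let $p\neq q$ be these points and $X=V\cup\{p,q\}$. By proposition \ref{stars} and lemma \ref{intersection}(2),
\[0\neq[p,q]\in R_{\{p,q\}}(P)\cap R_X(\K_v)=R_{\{p,q\}}(\K_v).\]

(3) We use induction on the dimension; for $3$-polytopes the statement is trivial. If one of the points is an interior point of an edge $e$, then each of the others lies in a $2$-face containing $e$, and the claim follows since $P/e$ is a simplex. Otherwise one of them is a vertex $v$. By (1) and (2) the images of the others in $P/v$ are admissible and pairwise close, so they lie in a face of dimension at most $k-1$.
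\end{proof}

\begin{definition}
A finite set $W$ of admissible points is rigid if $R_W(P)=R(W)$. For $v\in W$ we denote by $W_v$ the set of points of $W$ close to $v$, including $v$ itself.
\end{definition}

\begin{remark}
\label{easy}
Let $W$ be rigid. By lemma \ref{intersection}, $W\cap F$ is rigid for every face $F$. Looking at the component at $v$ of the loads $[v,q]$, we see that $\lin{W_v}=\lin W$ for all $v\in W$.
\end{remark}

The rest of the section shows that rigid sets are bounded by simplices.

\begin{proposition}
\label{rigid}
Let $d\geq3$ and let $W$ be rigid with $\lin W=U$. Then every facet $\Pi$ of $\conv W$ which is not contained in the boundary of $P$ is a simplex with pairwise close vertices, and $\Pi=P\cap\lin\Pi$.
\end{proposition}

The proof is by induction on $d$ and rests on two lemmas.

\begin{lemma}
\label{dim3}
Let $d=3$ and let $W$ be rigid with $\dim\conv W\geq2$. Then every edge and every non-triangular $2$-face of $\conv W$ lies in a $2$-face of $P$.
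\end{lemma}
\begin{proof}
The polytope $C=\conv W$ is elementary. Each point of $W$ lies on an edge of $C$ and is thus admissible for $C$. For every $2$-face $G$ of $P$ the set $C\cap G$ is a face of $C$, and by rigidity the spaces $R(W\cap G)$ span $R(W)$. Now apply lemma \ref{intersection}(1) and (3) to $C$.
\end{proof}

\begin{lemma}
\label{projection}
Let $d\geq4$, let $W$ be rigid and $v\in W\cap V$. Then the image of $W_v\setminus\{v\}$ in $P/v$ is rigid.
\end{lemma}
\begin{proof}
Let $a,b\in W_v$. By proposition \ref{stars} and lemma \ref{intersection}(2) we can write $[a,b]=\sum_{F\in\K_v}\lambda_F$ with $\lambda_F\in R(W\cap F)$. A point of $W\setminus W_v$ lies in at most one member of $\K_v$, so each $\lambda_F$ is supported on $W_v\cap F$. By remark \ref{easy} this set spans $\lin{W\cap F}$, hence $\lambda_F\in R(W_v\cap F)$. Reducing modulo $v$, we obtain the image of $[a,b]$ as a combination of loads $[p,q]$ with $p,q$ in the image of $W_v\setminus\{v\}$ and close in $P/v$.
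\end{proof}

\begin{proof}[Proof of proposition \ref{rigid}]
The case $d=3$ follows from lemma \ref{dim3}, so let $d\geq4$. Let $v$ be a vertex of $\conv W$ and let $\Gamma$ be the affine cone with apex $v$ spanned by $W_v$. It is pointed and, by remark \ref{easy}, of dimension $d$. Consider a facet of $\Gamma$ whose hyperplane $H$ meets the interior of $P$.

We claim that this facet has exactly $d-1$ extreme rays, and that any two of them point into a common $3$-face of $P$. If $v\in V$, this follows from lemma \ref{projection} and the induction hypothesis for $P/v$. Otherwise $v$ is an interior point of an edge $e$, and $W_v$ lies in the union of the $2$-faces $G_1,\ldots,G_{d-1}$ containing $e$. If $H$ contained $e$, it would be spanned by some of the $G_i$ and would support $P$, because $P/e$ is a simplex. So $H$ contains at most one ray from $v$ into each $G_i$, and for dimension reasons the facet is spanned by $d-1$ such rays. Any two of the $G_i$ lie in a $3$-face, which proves the claim.

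Let $a_1,\ldots,a_{d-1}\in W_v$ be the farthest points of $W$ on these rays. For $i\neq j$ let $F$ be a $3$-face containing $v,a_i,a_j$. By lemma \ref{dim3} the tangent cone of $\conv(W\cap F)$ at $v$ is contained in $\Gamma$. Hence $va_i$ and $va_j$ are edges of a $2$-face of $\conv(W\cap F)$. Applying lemma \ref{dim3} again, we see that $a_i$ and $a_j$ are close. Thus $T=\{v,a_1,\ldots,a_{d-1}\}$ consists of pairwise close points. By lemma \ref{cliques}(3) the relative boundary of $\conv T$ lies in the boundary of $P$, so $P\cap H=\conv T$.

Next we show that $H$ supports $\conv W$. Choose $\ell,\mu\in U^*$ such that $\ell$ defines $H$, $\ell\leq0$ on $W_v$, $\mu(a_i)=0$ for all $i$, and $\mu(v)=1$. Put $B=\ell\wedge\mu$. For $p\in W$ let $m_p=B(p,\cdot)$ if $\ell(p)>0$, and $m_p=0$ otherwise. We check that $m$ vanishes on $[p,q]$ for close $p,q\in W$. Only the case $\ell(p)>0\geq\ell(q)$ needs an argument. Here the segment $pq$ contains a point $z\in\conv T$. If $\mu(z)\neq0$, every face containing $z$ would contain $v$, so $p$ would lie in $W_v$, which is false. Hence $\ell(z)=\mu(z)=0$, and $B(p,q)=0$ as required. Since $W$ is rigid, $m$ vanishes on $[p,v]$ for every $p\in W$. If $\ell(p)>0$, this value is $\ell(p)$. So $\ell\leq0$ on $W$.

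We have shown that every facet hyperplane of $\Gamma$ supports $\conv W$. Hence $\Gamma$ is the tangent cone of $\conv W$ at $v$. Taking for $v$ a vertex of $\Pi$ and $H=\lin\Pi$, we obtain $\conv T\subseteq\Pi\subseteq P\cap H=\conv T$.
\end{proof}

\section{Prime elementary polytopes}

By lemma \ref{cuts} the classification reduces to the prime case, which we now treat.

\begin{theorem}
\label{prime}
A prime elementary polytope of dimension $d\geq4$ is a pyramid or a second hypersimplex.
\end{theorem}

Until the end of its proof we assume that $P$ is prime, elementary, of dimension $d\geq4$, and not a pyramid. The idea is to find a triangle near which $P$ looks like a hypersimplex, and to reconstruct the circumscribed simplex from it. We say that an edge $ru$ leaves the facet $F$ at $r$ if $r\in F$ and $u\notin F$.

\begin{lemma}
\label{noapex}
Let $F$ be a facet and $u\in V\setminus F$. Then the vertices of $F$ close to $u$ do not span $\lin F$. In particular, at least two edges leave $F$ at each of its vertices.
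\end{lemma}
\begin{proof}
Let $A$ be the set of these vertices and $a,b\in A$. By proposition \ref{stars} and lemma \ref{intersection} we have $[a,b]=\sum_{G\in\K_u}\lambda_G$ with $\lambda_G\in R(V\cap F\cap G)$. A vertex of $F$ outside $A$ lies in at most one $G\in\K_u$, so $\lambda_G$ is supported on $A\cap G$. As $\dim(F\cap G)\leq2$ and no three vertices are collinear, $\lambda_G$ lies in $R(A\cap G)\subseteq R_A(P)$. Thus $A$ is rigid.

Suppose $\lin A=\lin F$. The loads $[u,a]$ with $a\in A$ are independent modulo $R(A)$, and $\dim R(A\cup\{u\})=\dim R(A)+|A|$. So $A\cup\{u\}$ is rigid. Since $P$ has no cut, proposition \ref{rigid} gives $P=\conv(A\cup\{u\})$. This is a pyramid, contrary to our assumption.

If $ru$ were the only edge leaving $F$ at $r$, then $r$ and all its neighbours in $F$ would be close to $u$. This proves the last claim.
\end{proof}

\begin{lemma}
\label{triangle}
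There are a triangular $2$-face $\Delta$ with vertices $z_1,z_2,z_3$ and facets $F_i\ni z_i$ with the following properties. The edges leaving $F_i$ at $z_i$ are exactly the two edges of $\Delta$ at $z_i$, and every $2$-face containing an edge of $\Delta$ is a triangle.
\end{lemma}
\begin{proof}
Consider pairs $(S,\K)$ as in proposition \ref{stars}, with $X=V$, for which
\[Z:=\{r\in V:E_r\neq U\}\]
is non-empty. They exist: by lemma \ref{noapex} there are two vertices $u,r$ which are not close, and we can take $(\{u\},\K_u)$. Fix such a pair which is maximal under inclusion. No vertex of $Z$ is close to a vertex of $S$. Call a bar covered if it lies in a member of $\K$. The covered bars form a basis of $R_V(\K)$, so
\begin{equation}
\label{count}
\#\{\text{uncovered bars}\}=\sum_{r\in Z}\codim E_r>0 .
\end{equation}

We first show that each $r\in Z$ lies in a member of $\K$. Suppose not, and let $T$ be the set of vertices outside $S$ with a neighbour in $S$. For $t\in T$ we compare with the larger pair $(S\cup\{t\},\K\cup\K_t)$. By maximality the $3$-faces containing $r$ and $t$ span $U$, so $t$ is close to $r$. Triangulate all $2$-faces at $r$ by the diagonals from $r$. Then the $[r,t]$ with $t\in T$ are distinct uncovered bars. If $\sum_t\alpha_tt\in\lin r$, then the load $\sum_t\alpha_t[r,t]$ is supported on $T$. It lies in $R_V(\K)$ by proposition \ref{stars}, so all $\alpha_t$ vanish. Hence $|T|\leq d$. As $T$ separates $r$ from $S$, lemma \ref{cuts} yields a cut, which is a contradiction.

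Let $F_r$ be a maximal member of $\K$ containing $r$. Suppose it is not a facet. Then it is the intersection of two larger faces. Both meet $S$ and neither belongs to $\K$, so by maximality and \eqref{count} both contain all uncovered bars. But $F_r$ contains none. Hence $F_r$ is a facet and $E_r=\lin{F_r}$.

By \eqref{count} there are now exactly $|Z|$ uncovered bars. On the other hand, at least two edges leave $F_r$ at each $r\in Z$, and these are uncovered. Counting endpoints, we conclude that exactly two edges leave $F_r$ at $r$, that they end in $Z$, and that there are no further uncovered bars. So the uncovered bars are edges and form disjoint cycles with vertex set $Z$. A $2$-face containing one of them is a triangle, since its diagonals would be uncovered.

Let $rr'$ and $rr''$ be the uncovered edges at $r$. In $P/r$ they give the only two vertices outside the facet $F_r/r$. These two are therefore adjacent, and every other vertex of $P/r$ is adjacent to one of them. In $P$ this means that $rr'r''$ is a triangular $2$-face, and that every other neighbour of $r$ is adjacent to $r'$ or $r''$.

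It remains to exclude a cycle $C$ of length at least $4$. For $r\in C$ the edge $r'r''$ is then covered, so $r''\in F_{r'}$ and therefore $F_{r''}=F_{r'}$. Thus the facets $F_r$ alternate along $C$ between two distinct facets $F$ and $F'$. Let $r\in C\cap F$ and let $a\in F$ be a neighbour of $r$. It is adjacent to $r'$ or $r''$, so it lies in $C$ or in $F'$. The vertices of $F$ outside $F'$ induce a connected graph, so they all lie in $C$. Every other vertex of $F$ is adjacent to one of them. Hence $F$ does not meet $S$, contradicting $F\in\K$.
\end{proof}

\begin{lemma}
\label{quotient}
The quotient $P/\Delta$ is a simplex.
\end{lemma}
\begin{proof}
We may assume $d\geq5$. The elementary polytope $Q=P/z_1$ has a facet $F=F_1/z_1$ and exactly two further vertices $p,q$. They are adjacent, and $P/\Delta=Q/pq$. By lemma \ref{noapex} the neighbours of $p$ in $F$ do not span $\lin F$. So all edges at $p$ other than $pq$ lie in a facet $M_p\not\ni q$, which is a pyramid with apex $p$. In the same way we get a facet $M_q$, a pyramid with apex $q$ over $L=M_q\cap F$. Every vertex of $F$ is adjacent to $p$ or $q$, and so lies in $M_p$ or in $L$.

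The vertex figure $Q/q$ is a pyramid over $L$ whose apex is the image of $p$. Hence $Q/pq\cong L$, and each vertex $c$ of $L$ lies in a $2$-face $G_c\supset pq$ with $Q/G_c\cong L/c$. In particular, all vertices of $Q$ are close to $p$.

Let $Y$ be the set of vertices of $L$ outside $M_p$. It is non-empty because $F\not\subseteq M_p$. A vertex $c\in Y$ is not adjacent to $p$. So $G_c$ is not a triangle, and by theorem \ref{monotone} the vertex $c$ is simple in $L$. Let $G$ be a $2$-face of $L$ containing $c$. A face containing $G$ and $p$ contains $G_c$, hence $q$, and so has dimension at least $4$. By lemma \ref{cliques}(2) for $Q$, the polygon $G$ has no diagonal.

Thus each $c\in Y$ forms, together with its neighbours in $L$, a complete graph on $\dim L+1$ vertices. Adjacent vertices of $Y$ give the same complete graph. Since $Y$ is connected and every other vertex of $L$ has a neighbour in $Y$, the polytope $L$ has only $\dim L+1$ vertices.
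\end{proof}

\begin{proof}[Proof of theorem \ref{prime}]
Let $x_1,x_2,x_3\in U^*$ define the facets $F_1,F_2,F_3$, and let $x_4,\ldots,x_{d+1}$ define the $d-2$ facets containing $\Delta$. We choose all of them non-negative on $P$. The $3\times3$ matrix $(x_i(z_j))$ has zero diagonal and positive entries elsewhere, so it is invertible. With lemma \ref{quotient} it follows that $x_1,\ldots,x_{d+1}$ are coordinates on $U$. The polytope $P$ lies in the non-negative orthant, and two vertices are close whenever the union of their supports has at most three elements. We show that every two-element subset of $\{1,\ldots,d+1\}$ is the support of a vertex. For the subsets of $\{1,2,3\}$ we take the $z_i$.

Let $j\geq4$. The $3$-face on which $x_l=0$ for all $l\geq4$, $l\neq j$ contains a $2$-face other than $\Delta$ at the edge $z_1z_2$. By lemma \ref{triangle} this is a triangle whose third vertex $c_{3j}$ lies in $F_1\cap F_2$. So the support of $c_{3j}$ is $\{3,j\}$ or $\{j\}$. We define $c_{1j}$ and $c_{2j}$ in the same way. No vertex has support $\{j\}$. Indeed, such a vertex would be close to $z_1,z_2,z_3$ and to all $c_{1l}$ with $l\neq j$. These span the hyperplane $x_j=0$, contrary to lemma \ref{noapex}. Hence $c_{ij}$ has support $\{i,j\}$.

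Now let $4\leq j<k$. Denote by $\Psi$ the face on which all coordinates other than $x_1,x_2,x_3,x_j,x_k$ vanish, and put $\Psi_i=\Psi\cap F_i$. To find a vertex with support $\{j,k\}$ it suffices to show that $\Psi_1\cap\Psi_2\cap\Psi_3\neq\emptyset$. Let $N$ consist of the nine vertices $z_i,c_{ij},c_{ik}$ with $i\leq3$. Its affine hull has dimension $4$, so $\dim R(N)=26$. Each set $N\cap\Psi_i$ has five points and an affine hull of dimension $3$, so $\dim R(N\cap\Psi_i)=9$. Hence the solutions of
\[\lambda_0+\lambda_1+\lambda_2+\lambda_3=0,\qquad\lambda_0\in R(\{z_1,z_2,z_3\}),\quad\lambda_i\in R(N\cap\Psi_i)\ \ (i=1,2,3)\]
form a space of dimension at least $3+27-26=4$. By lemma \ref{intersection} every solution satisfies
\[\lambda_1\in R(V\cap\Psi_1\cap\Psi_2)+R(V\cap\Psi_1\cap\Psi_3).\]
Suppose that $\Psi_1\cap\Psi_2\cap\Psi_3=\emptyset$. Then the two summands of $\lambda_1$ have disjoint supports, so both are supported on $N$. They are therefore multiples of $[c_{3j},c_{3k}]$ and $[c_{2j},c_{2k}]$. The analogous statements hold for $\lambda_2$ and $\lambda_3$, and they force $\lambda_0=0$. The three loads $[c_{ij},c_{ik}]$ are independent, so the solution space has dimension at most $6-3=3$. This is a contradiction.

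Choose one vertex for each two-element support. For every $i$, the $d$ chosen vertices with $x_i>0$ span a hyperplane $H_i$ which meets the orthant exactly in the cone over them. Since $P$ has no cut, $H_i$ supports $P$. Cutting off the $d+1$ coordinate rays from the orthant by the $H_i$ leaves the cone over the chosen vertices. So $P$ is the convex hull of one interior point on each edge of a simplex, up to a projective transformation. This is a second hypersimplex.
\end{proof}

\begin{corollary}
\label{classification}
A polytope of dimension $d\geq3$ is elementary if and only if it can be divided by successive cuts into pieces each of which is a $k$-fold pyramid, for some $k\geq0$, over a $3$-polytope or over a second hypersimplex.
\end{corollary}
\begin{proof}
Such polytopes are elementary by lemma \ref{cuts} and example \ref{examples}. Conversely, we cut an elementary polytope until all pieces are prime. They are elementary by lemma \ref{cuts}. The base of a prime elementary pyramid of dimension at least $4$ is elementary. It is also prime, since the pyramid over a cut is a cut. So the claim follows by repeated use of theorem \ref{prime}.
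\end{proof}

\begin{remark}
If $P$ is simplicial, then so are its pieces. For $d\geq4$ they must then be simplices, and we recover the classical statement that $P$ is stacked.
\end{remark}

\section{Realisation spaces of elementary polytopes}

The realisation space $\Real(P)$ is the semialgebraic set of all polytopes with the same labelled face lattice as $P$, modulo affine maps. For a $3$-polytope, Steinitz proved that it is an open ball of dimension $f_1-6$ and that the realisations with rational vertices are dense \cite[chapter 13]{gruenbaum}, \cite[section 13]{RG}. The classification allows us to pass to higher dimensions.

\begin{theorem}
\label{steinitz}
Let $P$ be an elementary polytope of dimension $d\geq3$. Then $P$ can be approximated arbitrarily well by combinatorially equivalent polytopes with rational vertices. Moreover, $\Real(P)$ is contractible and has dimension $f_0+f_{d-1}-2(d+1)$.
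\end{theorem}

It is convenient to work with cones. Let $\Cone(P)$ be the space of families of vectors in $U$, indexed by $V$, which generate the rays of a pointed cone with the labelled face lattice of $P$, modulo $\mathrm{GL}(U)$. Vertices chosen along a complete flag of faces give a basis of $U$ in every realisation. We use this basis to put coordinates on $\Cone(P)$. The facet equations are then rational functions of the coordinates.

\begin{lemma}
\label{gluing}
Let a cut divide $P$ into $P_1$ and $P_2$, and let $k$ be the number of facets of $P$ with vertices strictly on both sides. Then there is a homeomorphism
\[\Cone(P)\cong\Cone(P_1)\times\Cone(P_2)\times\R_{>0}^{d+1-k}\]
which is given in both directions by rational functions over $\Q$.
\end{lemma}
\begin{proof}
The vertex set $T$ of the cut separates the graph. By lemma \ref{cuts} it spans a cut in every realisation of $P$. The facets of the two pieces are the cut and the parts of the facets of $P$, so the pieces realise $P_1$ and $P_2$.

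Conversely, take cones $C_1,C_2$ realising $P_1,P_2$. Use coordinates $x_0,\ldots,x_d$ and place both cones so that $T$ consists of the unit vectors $e_1,\ldots,e_d$, with $x_0\geq0$ on $C_1$ and $x_0\leq0$ on $C_2$. The remaining freedom for each cone consists of the shears fixing the hyperplane $x_0=0$ and the positive rescalings of $x_0$. We fix $C_1$ by requiring that its facets adjacent to the cut are given by $x_i\geq0$ for $1\leq i\leq d$, and that a chosen generator has $x_0=1$. The corresponding facets of $C_2$ are given by $x_i+b_ix_0\geq0$. The positions of $C_2$ are parametrised by $b\in\R^d$ and by the value of $-x_0>0$ on a chosen generator.

The union $C_1\cup C_2$ is convex if and only if all $b_i\geq0$. Necessity is seen near the facets of the cut. For sufficiency note that a segment from $C_1$ to $C_2$ then meets $x_0=0$ inside the cone over $T$. The facets of the union are those of $C_1$ and $C_2$ other than the cut, where the $i$-th adjacent pair merges exactly if $b_i=0$. So the union realises $P$ if and only if $k$ prescribed $b_i$ vanish and the others are positive.
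\end{proof}

\begin{proof}[Proof of theorem \ref{steinitz}]
Consider the pairs formed by a point of $\Cone(P)$ and a linear form which is positive on all generators. They make up an open subset of $\Cone(P)\times U^*$ with non-empty convex fibres over $\Cone(P)$. Dividing each generator by the value of the form identifies this subset with $\Real(P)\times\R_{>0}^{f_0}$. Hence $\Real(P)$ and $\Cone(P)$ are homotopy equivalent, and $\dim\Real(P)+f_0=\dim\Cone(P)+d+1$. By rescaling, rational realisations are dense in one space if and only if they are dense in the other. So it suffices to prove that $\Cone(P)$ is contractible, has dense rational points, and has dimension
\[\delta(P):=2f_0+f_{d-1}-3(d+1).\]
We check this along corollary \ref{classification}.

For $3$-polytopes it is the result of Steinitz. Taking a pyramid changes neither $\Cone$ nor $\delta$.

Let $P$ be a second hypersimplex with $d\geq4$. It has $2(d+1)$ facets, of which $d+1$ are not simplices. In any realisation, the equations of the latter map the generators to non-negative vectors whose supports are all the two-element sets. Such vectors span $\R^{d+1}$, so the equations are coordinates on $U$. Conversely, all such families of vectors realise $P$. Thus $\Cone(P)\cong\R_{>0}^{d(d+1)}/\R_{>0}^{d+1}\cong\R_{>0}^{(d-1)(d+1)}$, and $(d-1)(d+1)=\delta(P)$.

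Finally, in the situation of lemma \ref{gluing} we have
\[f_0(P)=f_0(P_1)+f_0(P_2)-d,\qquad f_{d-1}(P)=f_{d-1}(P_1)+f_{d-1}(P_2)-2-k.\]
Hence $\delta(P)=\delta(P_1)+\delta(P_2)+d+1-k$, and all three properties pass from $P_1$ and $P_2$ to $P$.
\end{proof}

\end{document}
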